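\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\title[Fluctuations of boundary driven asymmetric exclusion processes]
{Nonequilibrium fluctuations of boundary driven asymmetric exclusion
processes in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stationary density fluctuations of exclusion
processes in dimensions two and three, placed between two reservoirs
at different densities and driven parallel to them by a field of fixed
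strength, are Gaussian. The field removes the long-range correlations
of the modes which vary along it, and these modes relax in a time of
order $N^{4/3}$.
\end{abstract}

\maketitle

\section{Introduction}

Outside dimension one, the rigorous theory of nonequilibrium density
fluctuations is essentially confined to symmetric and weakly asymmetric
dynamics. Jara and Menezes \cite{jm} treated weakly asymmetric exclusion
on the torus, and Landim and Sethuraman \cite{ls} symmetric gradient
exclusion, both in dimension $d\le 3$. At fixed asymmetry, Gaussian
limits have been obtained in equilibrium: by Chang, Landim and Olla
\cite{clo} for $d\ge 3$, and recently by Moulard \cite{m} for $d=2$,
where the system is superdiffusive \cite{y}.

The picture is similar for steady states. For symmetric exclusion
between two reservoirs, Spohn \cite{s} found long-range correlations
given by the Green function of the domain; see also \cite{lmo}. For
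one-dimensional weakly asymmetric exclusion, the stationary covariance
was computed in \cite{delo}, and Gon\c calves, Landim and Milan\'es
\cite{glm} proved the dynamical fluctuations through a microscopic
Cole-Hopf transformation. A reaction-diffusion model is treated in
\cite{gjmm}. The results at fixed asymmetry \cite{del,bw} are
one-dimensional and rest on an exact solution. For $d\ge3$, a law of
large numbers was proved in \cite{bemm} for reservoir densities within
$O(1/N)$ of $1/2$.

This article derives the stationary fluctuations, and their evolution
in time, for exclusion processes in dimensions two and three in which
neither the asymmetry nor the difference of the reservoir densities is
small. The field is parallel to the reservoirs, so that it coexists
with a macroscopic density gradient. The basic example is the
asymmetric simple exclusion process, that is, the driven lattice gas of
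\cite{kls} without interaction. We allow finite-range rates which need
not be gradient, attractive or solvable. To our knowledge, no central
limit theorem was available for such steady states.

The limit differs from the one found for weak fields. Let $\alpha$,
$\beta$ be the densities of the reservoirs. Without field, the nonlocal
part of the covariance is $-(\beta-\alpha)^2(-\Delta)^{-1}$. With the
field, the Laplacian of the domain is replaced by the Laplacian of its
cross section, and all modes which vary along the field become white
noise.

The reason is that density waves travel at velocity $j'(\rho)$, where
$j$ is the flux, so that the density gradient acts on them as a shear.
A wave of length $N$ acquires in time $t$ a transverse wave number of
order $t/N^2$, and diffusion damps it by a factor $\exp\{-ct^3/N^4\}$.
It is thus renewed in a time $N^{4/3}$, before the longitudinal
diffusivity, finite or not, has any effect. In fluid mechanics this
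mechanism goes back to Kelvin and is called enhanced dissipation
\cite{bc,cg,wei}. That an imposed shear weakens long-range correlations
was predicted for fluids from fluctuating hydrodynamics \cite{ld,wada}.
Here the shear is produced by the nonlinearity itself.

The main difficulty is a Boltzmann-Gibbs principle with a polynomial
rate, for a stationary state which is not known. We apply the
Kipnis-Varadhan inequality directly to that state. The required
integration by parts holds up to an error controlled by the Fisher
information with respect to a product measure, which we show to be
$O(N^{d-4}\log N)$ for all $\alpha$ and $\beta$. The use of flows and of
sub-Gaussian bounds in this estimate is taken from \cite{jm}.

\section{Notation and Results}

\subsection{The model}

Fix $d\in\{2,3\}$, an integer $1\le n\le d-1$, and $0<\alpha<\beta<1$.
Let $\bb T_N=\bb Z/N\bb Z$ and
\begin{equation*}
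\Gamma_N=\bb T_N^{d-1-n}\times\{1,\dots,N-1\}\;,\qquad
\Lambda_N=\bb T_N^n\times\Gamma_N\;.
\end{equation*}
Sites are written $x=(x',x'')$, with $x'\in\bb T_N^n$. We call $x_d$ the
height of $x$, and the sets $\bb T_N^n\times\{x''\}$ fibres. We identify
$\bb Z^n$ with $\bb Z^n\times\{0\}\subset\bb Z^d$. The state space is
$\{0,1\}^{\Lambda_N}$, with the convention that $\eta_x=\alpha$ at
height $0$ and $\eta_x=\beta$ at height $N$.

Let $\mc B$ be the set of bonds $(x,x+e_i)$, $1\le i\le d$, of
$\bb T_N^{d-1}\times\bb Z$ with at least one endpoint in $\Lambda_N$,
and let $\mc B^\perp$ be the subset for which $i>n$. The configuration
$\sigma^{x,y}\eta$ is obtained by exchanging $\eta_x$ and $\eta_y$, and
$\sigma^x\eta$ by flipping $\eta_x$. For $b=(x,y)$, let
$\sigma^b=\sigma^{x,y}$ if both endpoints lie in $\Lambda_N$. Otherwise,
$\sigma^b$ flips the endpoint which does. The generator, which is not
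speeded up, is $L=L^\perp+L^\parallel$, where
\begin{equation*}
\begin{split}
(L^\perp f)(\eta)&=\sum_{b\in\mc B^\perp}a_b(\eta)\,
\{f(\sigma^b\eta)-f(\eta)\}\;,\\
(L^\parallel f)(\eta)&=\sum_{x\in\Lambda_N}\sum_{z\in\bb Z^n}
r_z(\tau_x\eta)\,\{f(\sigma^{x,x+z}\eta)-f(\eta)\}\;.
\end{split}
\end{equation*}
Here $a_{(x,y)}=\eta_x(1-\eta_y)+\eta_y(1-\eta_x)$,
$(\tau_x\eta)_z=\eta_{x+z}$, and $r_z=c_z\,\eta_0(1-\eta_z)$. The $c_z$
are nonnegative cylinder functions on $\{0,1\}^{\bb Z^n}$, independent
of $N$, and all but finitely many vanish. Thus $L^\perp$ is symmetric
exclusion across the fibres, with reservoirs, and $L^\parallel$ drives
the particles inside each fibre. The flux is the polynomial
$j(\rho)=\sum_z z\,E_\rho[r_z]$, where $E_\rho$ is the expectation for
the Bernoulli measure of density $\rho$. We assume the following.

\begin{itemize}
\item[(H1)] For large $N$, the Bernoulli measures on
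$\{0,1\}^{\bb T_N^n}$ are stationary for the dynamics with rates $r_z$.
\item[(H2)] For each $1\le i\le n$, at least one of the functions
$c_{e_i}$, $c_{-e_i}$ is strictly positive.
\item[(H3)] There is $\kappa>0$ such that
$|k\cdot j''(\rho)|\ge\kappa^{-1}|k|^{-\kappa}$ for all
$k\in\bb Z^n\setminus\{0\}$ and $\rho\in[\alpha,\beta]$.
\end{itemize}

For $n=1$, (H3) only says that $j''$ does not vanish on
$[\alpha,\beta]$. If the $c_z$ are constants, (H1) holds and
$j(\rho)=\rho(1-\rho)\,\mf m$, where $\mf m=\sum_z zc_z$. Then (H3)
holds for every $\mf m\ne0$ if $n=1$, and for almost every $\mf m$ if
$n=2$. Totally asymmetric jumps are allowed. Adding any speed-change
exchange dynamics in the fibres which is reversible for the Bernoulli
measures does not alter $j$, and gives examples which are neither
gradient nor attractive.

Throughout, $N$ is large, and $C$, $c$ are positive constants which do
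not depend on $N$ and may change from line to line. Let
$R(\eta,\xi)$ be the jump rates of $L$. By (H2),
\begin{equation}
\label{ell}
R(\eta,\sigma^b\eta)+R(\sigma^b\eta,\eta)\ge c
\quad\text{whenever $b\in\mc B$ and $\sigma^b\eta\ne\eta$}\;.
\end{equation}

\subsection{The stationary profile}

The chain is irreducible. Its stationary state $\mu=\mu_N$ is therefore
unique, and invariant under the translations of $\bb T_N^{d-1}$. Let
$\{\eta(t):t\in\bb R\}$ be the stationary process, $\bb E$ the
corresponding expectation and $\|\cdot\|_2$ the $L^2$ norm. Set
\begin{equation*}
\rho(u)=\alpha+(\beta-\alpha)u\;,\quad \chi(u)=\rho(u)[1-\rho(u)]\;,
\quad v(u)=j'(\rho(u))\;,
\end{equation*}
and $\rho_x=\rho(x_d/N)$, $\chi_x=\chi(x_d/N)$,
$\bar\eta_x=\eta_x-\rho_x$, $\delta=(\beta-\alpha)/N$.

Let $\Delta^\perp$ be the discrete Laplacian in the variable $x''$, with
zero boundary values at heights $0$ and $N$. Then
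$L^\perp\eta_x=(\Delta^\perp\bar\eta)_x$. Translation invariance gives
$E_\mu[L^\parallel\eta_x]=0$, and hence $E_\mu[\eta_x]=\rho_x$. We denote
by $\nu$ the product measure with the same marginals. It is not
stationary.

\subsection{Nonequilibrium fluctuations}

Let $\Gamma=\bb T^{d-1-n}\times[0,1]$ and $\Lambda=\bb T^n\times\Gamma$,
where $\bb T=\bb R/\bb Z$, and let $\Delta_\Gamma$ be the Dirichlet
Laplacian on $\Gamma$. We regard $\chi$ and $v$ as functions of the last
coordinate. For $G:\Lambda_N\to\bb C$, the density fluctuation field is
\begin{equation*}
Y_t(G)=N^{-d/2}\sum_{x\in\Lambda_N}G(x)\,\bar\eta_x(t)\;.
\end{equation*}
For a real function $F\in C^\infty(\Lambda)$ we write $Y_t(F)$ for
$Y_t(F(\cdot/N))$, and we set
\begin{equation*}
F_k(u'')=\int_{\bb T^n}F(u',u'')\,e^{-2\pi\ii k\cdot u'}du'\;,
\quad k\in\bb Z^n\;.
\end{equation*}
In particular, $F_0$ is the average of $F$ along the fibres.

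\begin{theorem}
\label{t1}
Assume {\rm (H1)--(H3)}. As $N\to\infty$, the finite-dimensional
distributions and the covariances of
$\{Y_0(F):F\in C^\infty(\Lambda)\}$ converge to those of the centered
Gaussian field with covariance
\begin{equation*}
\mc C(F,H)=\int_\Lambda\chi\,F\,H\;-\;(\beta-\alpha)^2
\int_\Gamma F_0\,(-\Delta_\Gamma)^{-1}H_0\;.
\end{equation*}
\end{theorem}

For given $d$ and $n$, the limit does not depend on the rates $c_z$. It
does depend, discontinuously, on the direction of the field. Consider
nearest-neighbor exclusion in $d=3$, with rate $1+\mf m_i$ in the
direction $e_i$, $i=1,2$, and rate $1$ in the other directions. If
$\mf m_1>0=\mf m_2$, we take $n=1$, and the correlations are given by a
two-dimensional Green function. For almost every $\mf m_2>0$, however
small, we take $n=2$, and they are given by the Green function of an
interval.

To describe the evolution, we follow the field along the
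characteristics, whose velocity depends on the height:
\begin{equation*}
Z_t(F)=Y_{tN^{4/3}}(F^{(t)})\;,\qquad
F^{(t)}(u)=F\big(u'-tN^{1/3}v(u_d),\,u''\big)\;.
\end{equation*}
Let $\gamma_k(u)=\frac13\,[2\pi k\cdot v'(u_d)]^2$. It is strictly
positive for $k\neq0$.

\begin{theorem}
\label{t2}
Assume {\rm (H1)--(H3)}. The finite-dimensional distributions and the
covariances of $\{Z_t(F):t\in\bb R,\,F\in C^\infty(\Lambda)\}$ converge
to those of a centered Gaussian process, and
\begin{equation*}
\begin{split}
\lim_{N\to\infty}\bb E[Z_t(F)Z_s(H)]
&=\sum_{k\in\bb Z^n}\int_\Gamma\chi\,F_k\,\overline{H_k}\,
e^{-\gamma_k|t^3-s^3|}\\
&\quad-(\beta-\alpha)^2\int_\Gamma F_0\,(-\Delta_\Gamma)^{-1}H_0\;.
\end{split}
\end{equation*}
\end{theorem}

Each mode $k\ne0$ is thus an Ornstein-Uhlenbeck process run with the
clock $t^3$. The mode $k=0$ is frozen on this scale, and evolves on the
diffusive one.

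\begin{theorem}
\label{t3}
Assume {\rm (H1)--(H3)}. The finite-dimensional distributions and the
covariances of $\{Y_{tN^2}(F):t\in\bb R,\,F\in C^\infty(\Lambda)\}$
converge to those of a centered Gaussian process. The covariance at
equal times is $\mc C$, and for $t>s$,
\begin{equation*}
\lim_{N\to\infty}\bb E[Y_{tN^2}(F)\,Y_{sN^2}(H)]
=\mc C\big(e^{(t-s)\Delta_\Gamma}F_0,\,H_0\big)\;.
\end{equation*}
\end{theorem}

Theorems \ref{t1} and \ref{t3} remain true for fields of any strength
between $1/N$, excluded, and $1$; see Remark \ref{weak}. We do not treat
dimensions $d\ge4$, fluxes with an inflection point in $[\alpha,\beta]$,
or rational directions of the field other than the axes.

In Section \ref{s3} we approximate the density field by a stochastic
integral and state two propositions, from which the theorems are deduced
in Section \ref{s4}. The propositions are proved in Sections \ref{s5}
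and \ref{s6}. They depend on estimates of the stationary state, obtained
in Sections \ref{s7} and \ref{s8}, and on the deterministic estimates of
Section \ref{s9}.

\section{A linear approximation of the density field}
\label{s3}

For $k\in\bb Z^n$, let $\mf e_k(x)=\exp\{2\pi\ii k\cdot x'/N\}$. A
function of mode $k$ is a function $G(x)=\mf e_k(x)\psi(x'')$, where
$\psi:\Gamma_N\to\bb C$; the label $k$ is part of the data. Functions on
$\Lambda_N$ are extended by zero. Let
\begin{equation*}
\varphi_k(x)=\frac{2\pi}{N}\,k\cdot v(x_d/N)\;,\qquad
\mc A_k=\Delta^\perp+\ii\varphi_k\;,\qquad
P_tG=\mf e_k\,e^{t\mc A_k}\psi\;.
\end{equation*}
Write $\langle G,H\rangle_N=N^{-d}\sum_xG(x)\overline{H(x)}$,
$\|G\|_N^2=\langle G,G\rangle_N$, and $\nabla_bG=G(y)-G(x)$ for
$b=(x,y)$. Since $\varphi_k$ is real, the Feynman-Kac formula and the
Dirichlet boundary condition give
\begin{equation}
\label{contr}
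\|P_tG\|_\infty\le\|G\|_\infty\;,\qquad
\|P_tG\|_N\le e^{-ct/N^2}\|G\|_N\;.
\end{equation}
Differentiating $\|P_tG\|_N^2$, we also obtain
\begin{equation}
\label{energy}
N^{-d}\int_0^\infty\sum_{b\in\mc B^\perp}|\nabla_bP_tG|^2\,dt
=\tfrac12\,\|G\|_N^2\;.
\end{equation}

Let $dM_s(x)$ be the increment of $\eta_x(s)$ due to the transitions of
$L^\perp$, minus its compensator $(L^\perp\eta_x)(s)\,ds$. For $G$ of
mode $k$, define
\begin{equation*}
W_t(G)=N^{-d/2}\sum_{x\in\Lambda_N}\int_{-\infty}^t(P_{t-s}G)(x)\,dM_s(x)\;.
\end{equation*}
A transition across $b$ occurs at rate $a_b\le1$ and changes
$\sum_xG(x)\eta_x$ by $\pm\nabla_bG$. By \eqref{energy}, the integral
converges in $L^2$ and
\begin{equation}
\label{Wbound}
\|W_t(G)\|_2\le\|G\|_N\;.
\end{equation}

\begin{proposition}
\label{p1}
There is a finite constant $C_0$ such that, for all $k\in\bb Z^n$, all
$G$ of mode $k$ and all $t\in\bb R$,
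\begin{equation*}
\|Y_t(G)-W_t(G)\|_2\le C_0\,(1+|k|)^{C_0}\,\|G\|_\infty\,N^{-1/7}\;.
\end{equation*}
\end{proposition}

For two functions $G$, $H$, each of some mode, set
\begin{equation}
\label{CN}
\mc C_N(G,H)=\langle\chi G,H\rangle_N
-2\delta^2\int_0^\infty\langle P_rG,P_rH\rangle_N\,dr\;.
\end{equation}

\begin{proposition}
\label{p2}
Fix $k_1,\dots,k_m\in\bb Z^n$. For each $N$, let $t_1,\dots,t_m$ be real
numbers and let $G_i$ be a function of mode $k_i$, with
$\|G_i\|_\infty$ bounded uniformly in $N$. If $t_i\ge t_l$, then
\begin{equation*}
\bb E\big[W_{t_i}(G_i)\,\overline{W_{t_l}(G_l)}\big]
-\mc C_N(P_{t_i-t_l}G_i,G_l)\longrightarrow0\;.
\end{equation*}
If the variance of $X_N=\operatorname{Re}\sum_iW_{t_i}(G_i)$ has a
limit, then $X_N$ converges in law to a centered Gaussian variable with
that variance.
\end{proposition}

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}
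\label{s4}

Each variable in the three theorems is a series
$\sum_kY_\tau(\mf e_k\psi_k)$, for some time $\tau$, where
$|\psi_k|=|F_k(\cdot/N)|$. By Proposition \ref{p1} and \eqref{Wbound},
the $L^2$ norm of the term of index $k$ is at most
$C(1+|k|)^{C_0}\|F_k\|_\infty$. This bound is summable and does not
depend on $N$. The limiting covariances are continuous in
$L^2(\Lambda)$. We may therefore assume that only finitely many $F_k$
are nonzero, and replace $Y$ by $W$. By Proposition \ref{p2} and the
Cram\'er-Wold device, it remains to compute the limits of $\mc C_N$.

By \eqref{contr}, $|\mc C_N(G,H)|\le C\|G\|_N\|H\|_N$. If $G$ and $H$
have different fixed modes, $\mc C_N(G,H)=0$ for large $N$. If they are
bounded and have the same mode $k$, then
\begin{equation}
\label{CNk}
\mc C_N(G,H)=\langle\chi G,H\rangle_N-
\begin{cases}
O(N^{-2/3})\;,&k\ne0\;,\\
(\beta-\alpha)^2\,\langle G,(-N^2\Delta^\perp)^{-1}H\rangle_N\;,&k=0\;.
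\end{cases}
\end{equation}
The first line follows from Lemma \ref{decay}.

The eigenfunctions of $\Delta_\Gamma$ restrict to eigenfunctions of
$N^2\Delta^\perp$, and the eigenvalues converge. Approximating $F_0$ and
$H_0$ in $L^2(\Gamma)$ by finite sums of eigenfunctions, we see that for
$t\ge0$,
\begin{equation}
\label{zero}
\mc C_N\big(P_{tN^2}F_0(\cdot/N),H_0(\cdot/N)\big)\longrightarrow
\mc C(e^{t\Delta_\Gamma}F_0,H_0)\;.
\end{equation}
Theorem \ref{t1} follows from \eqref{CNk}, from \eqref{zero} with $t=0$,
and from Parseval's identity. Theorem \ref{t3} follows as well, because
$\|P_{tN^2}G\|_N\to0$ for $t>0$ and bounded $G$ of mode $k\neq0$, by
Lemma \ref{decay}.

We turn to Theorem \ref{t2}. The component of mode $k$ of $F^{(t)}$ is
$\mf e_kF_k\exp\{-\ii tN^{4/3}\varphi_k\}$. By Lemma \ref{kelvin}, for
$s\le t$, its image under $P_{(t-s)N^{4/3}}$ is
\begin{equation*}
\mf e_k\,F_k\,e^{-\gamma_k(t^3-s^3)}\exp\{-\ii sN^{4/3}\varphi_k\}\;,
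\end{equation*}
up to an error which vanishes in the norm $\|\cdot\|_N$. The last factor
cancels in the scalar product with the component of mode $k$ of
$H^{(s)}$. We conclude by \eqref{CNk} and by \eqref{zero} with $t=0$.
\qed

\section{Proof of Proposition \ref{p1}}
\label{s5}

We use two estimates on the stationary state, both proved in Section
\ref{s8}. For a probability density $g$ with respect to $\nu$, let
$\Ent(g)=\int g\log g\,d\nu$. Recall the entropy inequality
$\int fg\,d\nu\le\Ent(g)+\log\int e^f d\nu$. Let $h=d\mu/d\nu$, and
write $\bar\eta_A=\prod_{x\in A}\bar\eta_x$.

\begin{lemma}
\label{entropy}
We have $\Ent(h)\le CN^{d-2}\log N$.
\end{lemma}

\begin{lemma}[Boltzmann-Gibbs principle]
\label{bg}
Fix a finite set $A\subset\bb Z^n$ with $|A|\ge2$. For every $T>0$ and
every family $G_s:\Lambda_N\to\bb C$ which is of class $C^1$ in $s$ and
satisfies $|G_s|\le1$,
\begin{equation*}
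\Big\|\int_0^TN^{-d/2}\sum_{x\in\Lambda_N}G_s(x)\,\bar\eta_{x+A}(s)\,ds
\Big\|_2\le C\,(\log N)^2\,\big\{\sqrt T+T\,N^{d/2-2}\big\}\;.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p1}]
We may assume that $t=0$ and $\|G\|_\infty\le1$. Let $G_s=P_{-s}G$ for
$s\le0$, so that $|G_s|\le1$. Write $Y(G)$ for the field as a function of
the configuration. Since $L^\perp Y(G)=Y(\Delta^\perp G)$, Dynkin's
formula gives, for $T>0$,
\begin{equation}
\label{dynkin}
\begin{split}
Y_0(G)-W_0(G)&=Y_{-T}(P_TG)-W_{-T}(P_TG)+M^\parallel\\
&\quad+\int_{-T}^0\big\{L^\parallel Y(G_s)-Y(\ii\varphi_kG_s)\big\}
(\eta(s))\,ds\;,
\end{split}
\end{equation}
where $M^\parallel$ is the martingale term due to the transitions of
$L^\parallel$. If $k=0$, the last two terms vanish, and we let
$T\to\infty$ to obtain $Y_0(G)=W_0(G)$.

Let $k\ne0$. By Lemma \ref{decay}, we can choose
$T=C|k|^\kappa N^{4/3}\log N$ so that $\|P_TG\|_N\le N^{-3}$. As
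$|Y(H)|\le N^{d/2}\|H\|_N$, the first two terms on the right of
\eqref{dynkin} have $L^2$ norm at most $N^{-1}$. The jumps of
$M^\parallel$ are bounded by $C|k|N^{-1-d/2}$ and occur at total rate at
most $CN^d$. Hence $\|M^\parallel\|_2\le C|k|\sqrt T/N$.

To estimate the integral, note that
\begin{equation*}
L^\parallel Y(G_s)=N^{-d/2}\sum_xG_s(x)\sum_z[\mf e_k(z)-1]\,
r_z(\tau_x\eta)\;.
\end{equation*}
Expand $r_z=\sum_A\hat r_z(A,\rho)\prod_{y\in A}(\eta_y-\rho)$ at
$\rho=\rho_x$, which is constant on each fibre. The sum is finite and
the coefficients are bounded. The set $A=\varnothing$ contributes
nothing, because $[\mf e_k(z)-1]\sum_{x'}\mf e_k(x)=0$. After a change of
variables, the singletons contribute $Y(\zeta G_s)$, where
\begin{equation*}
\zeta(x)=\sum_{z,y}[\mf e_k(z)-1]\,\mf e_k(-y)\,\hat r_z(\{y\},\rho_x)
=\ii\varphi_k(x)+O(|k|^2N^{-2})\;.
\end{equation*}
We used here that $\sum_y\hat r_z(\{y\},\rho)=(d/d\rho)E_\rho[r_z]$.

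By Hoeffding's inequality, $\int\exp\{c|Y(H)|^2\}\,d\nu\le2$ whenever
$|H|\le1$. By the entropy inequality and Lemma \ref{entropy},
$E_\mu|Y(H)|^2\le CN^{d-2}\log N$. The time integral of
$Y([\zeta-\ii\varphi_k]G_s)$ therefore has $L^2$ norm at most
$C|k|^2\,T\,N^{d/2-3}\log N$.

Finally, each set with $|A|\ge2$ gives a term of the form considered in
Lemma \ref{bg}, multiplied by $C|k|/N$. Adding all the bounds,
\begin{equation*}
\|Y_0(G)-W_0(G)\|_2\le C\,|k|^{2+\kappa}\,(\log N)^3\,
\big\{N^{-1/3}+N^{d/2-5/3}\big\}\;.
\end{equation*}
Since $d\le3$, the expression in braces is at most $2N^{-1/6}$.
\end{proof}

\section{Proof of Proposition \ref{p2}}
\label{s6}

We start with a law of large numbers along the fibres. For
$b\in\mc B^\perp$ and $k\in\bb Z^n$, let
\begin{equation*}
\Xi_{b,k}=N^{-n}\sum_{z\in\bb T_N^n}\mf e_k(z)\,
\{a_{b+z}-E_\nu[a_b]\}\;.
\end{equation*}

\begin{lemma}
\label{lln}
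Uniformly in $b$ and $k$, $E_\mu|\Xi_{b,k}|^2\le CN^{-1}\log N$.
\end{lemma}

\begin{proof}
Under $\nu$ the summands are independent, bounded and centered, so that
$\int\exp\{cN^n|\Xi_{b,k}|^2\}\,d\nu\le2$. There are
$K=\lfloor N/2\rfloor^{d-1-n}$ translates of $\Xi_{b,k}$ by elements of
$\bb T_N^{d-1}$ with disjoint supports. They are independent under $\nu$
and identically distributed under $\mu$. The entropy inequality, applied
to the sum of their squared moduli, gives
\begin{equation*}
cN^nK\,E_\mu|\Xi_{b,k}|^2\le\Ent(h)+K\log2\;.
\end{equation*}
It remains to apply Lemma \ref{entropy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Let $G=P_{t_i-t_l}G_i$ and $H=G_l$. The total predictable covariation of
the stochastic integrals $W_{t_i}(G_i)$ and $\overline{W_{t_l}(G_l)}$ is
\begin{equation}
\label{qv}
N^{-d}\int_0^\infty\sum_{b\in\mc B^\perp}a_b(\eta(t_l-r))\,
\nabla_bP_rG\;\overline{\nabla_bP_rH}\;dr\;.
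\end{equation}
Translating $b$ by $z\in\bb T_N^n$ multiplies the product of gradients by
$\mf e_{k_i-k_l}(z)$. Sum first over these translations. By Lemma
\ref{lln}, \eqref{energy} and the Schwarz inequality, replacing $a_b$ by
$E_\nu[a_b]$ changes \eqref{qv} by a term which vanishes in $L^1$. For
$b=(x,y)$ we have $E_\nu[a_b]=\chi_x+\chi_y+(\rho_x-\rho_y)^2$, and the
last term is negligible by \eqref{energy}.

The second difference of $\chi_x$ in the direction $e_d$ equals
$-2\delta^2$. Hence, for functions $f$, $g$ which vanish outside
$\Lambda_N$, a summation by parts gives
\begin{equation*}
\sum_{b=(x,y)\in\mc B^\perp}(\chi_x+\chi_y)\,\nabla_bf\,\nabla_b\bar g
=-\sum_x\chi_x\,(f\Delta^\perp\bar g+\bar g\Delta^\perp f)(x)
-2\delta^2\sum_x(f\bar g)(x)\;.
\end{equation*}
Take $f=P_rG$ and $g=P_rH$. If $k_i=k_l$, the first sum on the right is
$N^d(d/dr)\langle\chi P_rG,P_rH\rangle_N$, because the two terms which
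contain $\varphi_{k_i}$ cancel. Integrating in $r$, we find that
\eqref{qv} differs from $\mc C_N(G,H)$ by a term which vanishes in $L^1$.
The same is true if $k_i\ne k_l$, as all the deterministic sums then
vanish for large $N$. This proves the first assertion.

The conjugate of a function of mode $k$ has mode $-k$, and $P_t$ commutes
with conjugation. Thus $X_N$ is the terminal value of a real martingale
to which the previous computation applies. Its total predictable
quadratic variation differs from $\bb E[X_N^2]$ by a term which vanishes
in $L^1$, and its jumps are bounded by $CN^{-d/2}$. The second assertion
follows from the martingale central limit theorem
\cite[Section VIII.3]{js}.
\end{proof}

\begin{remark}
\label{weak}
Theorems \ref{t1} and \ref{t3} also hold if $L^\parallel$ is replaced by
$L^{\rm s}+\epsilon_NL^\parallel$, where $L^{\rm s}$ is symmetric simple
exclusion in the fibres, $\epsilon_N\le1$ and $N\epsilon_N\to\infty$.
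Sections \ref{s7} and \ref{s8} are unchanged, since they use the dynamics
in the fibres only through \eqref{ell} and the invariance of $\nu$.
Replace $\mc A_k$ by $\Delta^\perp+\ii\epsilon_N\varphi_k-\vartheta_k$,
where $0\le\vartheta_k\le C|k|^2N^{-2}$ is minus the eigenvalue of the
Laplacian of the fibre on $\mf e_k$. The proof of Lemma \ref{decay}
gives the same bound with $N^{4/3}$ replaced by
$\tau_N=\epsilon_N^{-2/3}N^{4/3}=o(N^2)$.

In \eqref{dynkin}, the drift and the quadratic variation due to
$L^\parallel$ now carry a factor $\epsilon_N$. As
$\epsilon_N\tau_N\le N^{4/3}$, they satisfy the same bounds. The variance
of the martingale due to $L^{\rm s}$, the contribution of $\vartheta_k$
to the computation of \eqref{qv}, and the error in \eqref{CNk} are all at
most $C|k|^{2+\kappa}\tau_N/N^2$. Proposition \ref{p1} thus holds with
$N^{-1/7}+\sqrt{\tau_N}/N$ in place of $N^{-1/7}$, which suffices.
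\end{remark}

\section{Integration by parts and exponential estimates}
\label{s7}

Let $\omega_x=\bar\eta_x/\chi_x$ for $x\in\Lambda_N$, and $\omega_x=0$ at
the other sites of $\bb T_N^{d-1}\times\bb Z$. Write
$\omega_A=\prod_{x\in A}\omega_x$. A \emph{move} $\mf a$ is a bond of
$\mc B$ or a site of $\Lambda_N$. For a bond $b=(x,y)$ and for a site
$x$, set
\begin{equation*}
J_b=\omega_x-\omega_y+(\rho_x-\rho_y)\,\omega_x\omega_y\;,\quad
\lambda_b=1\;;\qquad J_x=\omega_x\;,\quad\lambda_x=1/N\;.
\end{equation*}
If both endpoints of $b$ lie in $\Lambda_N$, then
\begin{equation}
\label{Jb}
J_b=\frac{\eta_x(1-\eta_y)}{\rho_x(1-\rho_y)}
-\frac{\eta_y(1-\eta_x)}{\rho_y(1-\rho_x)}\;\cdot
\end{equation}
For every move, $J_{\mf a}$ is bounded, and $\nu(\eta)J_{\mf a}(\eta)$
changes sign under $\sigma^{\mf a}$.

A \emph{field} $w$ is a family of real functions $w_{\mf a}(\eta)$ such
that $w_{\mf a}\circ\sigma^{\mf a}=w_{\mf a}$. Let
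\begin{equation*}
\dv w=\sum_{\mf a}\lambda_{\mf a}J_{\mf a}w_{\mf a}\;,\qquad
|w|^2=\sum_{\mf a}w_{\mf a}^2\;.
\end{equation*}
Write $\partial_{\mf a}f=f\circ\sigma^{\mf a}-f$. For a positive density
$g$ with respect to $\nu$, let
\begin{equation*}
D(g)=\sum_{b\in\mc B}\int(\partial_b\sqrt g)^2\,d\nu\;,\qquad
\mc E_g(f)=\sum_{b\in\mc B}\int(\partial_bf)^2\,
\min\{g,g\circ\sigma^b\}\,d\nu\;.
\end{equation*}

To each move we attach a word $b_1,\dots,b_{|\mf a|}$ in the bonds. The
word of a bond is the bond itself. The word of a site $x$ descends the
column of $x$ to the bond joining heights $0$ and $1$, uses that bond
once, and climbs back. It has length $2x_d-1$, and the composition of the
corresponding maps is $\sigma^x$. The \emph{path} of $\mf a$ from $\eta$
is the sequence $\eta^0=\eta$, $\eta^i=\sigma^{b_i}\eta^{i-1}$. Since the
words are palindromes, the path from $\sigma^{\mf a}\eta$ is the same
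path reversed.

\begin{lemma}
\label{paths}
For every nonnegative function $\Phi(\eta,b)$,
\begin{equation*}
\sum_{\mf a}\lambda_{\mf a}^2\,|\mf a|\int\sum_{i=1}^{|\mf a|}
\Phi(\eta^{i-1},b_i)\,\nu(d\eta)\le C\sum_{b\in\mc B}\int\Phi(\eta,b)\,
\nu(d\eta)\;.
\end{equation*}
In particular, $\Ent(g)\le CN^2D(g)$ for every density $g$.
\end{lemma}

\begin{proof}
An exchange multiplies $\nu(\eta)$ by $1+O(1/N)$, and a flip multiplies
it by a factor bounded above and below. Hence $\nu(\eta)\le C\nu(\eta^i)$
along every path, and $\eta\mapsto\eta^i$ is a bijection. For a site,
$\lambda_x^2|x|\le2/N$, and a given bond occurs at most $2N$ times in
the words of all the sites together. This proves the inequality.

The logarithmic Sobolev inequality for product measures with marginals
in $[\alpha,\beta]$ reads
$\Ent(g)\le C\sum_x\int(\partial_x\sqrt g)^2d\nu$. Apply the Schwarz
inequality along the paths, and take $\Phi=(\partial_b\sqrt g)^2$.
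\end{proof}

The next lemma is an integration by parts for an arbitrary measure
$g\,d\nu$.

\begin{lemma}
\label{ibp}
Let $g$ be a positive density. There is a function $S\ge0$, with
$S^2\le CN^d$ and $\int S^2g\,d\nu\le CD(g)$, with the following
property. For every field $w$ we have $\dv w=V'+V''$, where $V'$ and
$V''$ depend linearly on $w$, $|V''|\le CS|w|$, and for all $f$,
\begin{equation*}
\Big(\int V'f\,g\,d\nu\Big)^2\le C\,\mc E_g(f)\int|w|^2g\,d\nu\;.
\end{equation*}
In particular, $(\int\dv w\;g\,d\nu)^2\le CD(g)\int|w|^2g\,d\nu$.
\end{lemma}

\begin{proof}
Let $m_{\mf a}(\eta)$ be the minimum of $g$ on the path of $\mf a$ from
$\eta$. Then $m_{\mf a}\le g$ and
$m_{\mf a}\circ\sigma^{\mf a}=m_{\mf a}$. Set
\begin{equation*}
V'=\sum_{\mf a}\lambda_{\mf a}J_{\mf a}w_{\mf a}\,\frac{m_{\mf a}}g\;,
\qquad
S^2=\sum_{\mf a}\lambda_{\mf a}^2\Big(1-\frac{m_{\mf a}}g\Big)^2\;.
\end{equation*}
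Clearly $S^2\le CN^d$, and the bound on $V''=\dv w-V'$ is the Schwarz
inequality. Moreover,
\begin{equation*}
g\,\Big(1-\frac{m_{\mf a}}g\Big)^2\le4\,(\sqrt g-\sqrt{m_{\mf a}})^2
\le4\,|\mf a|\sum_i(\partial_{b_i}\sqrt g)^2(\eta^{i-1})\;,
\end{equation*}
so that Lemma \ref{paths} bounds $\int S^2g\,d\nu$.

Since $\nu J_{\mf a}w_{\mf a}m_{\mf a}$ changes sign under
$\sigma^{\mf a}$,
\begin{equation*}
\int V'f\,g\,d\nu=-\frac12\sum_{\mf a}\lambda_{\mf a}
\int J_{\mf a}\,w_{\mf a}\,m_{\mf a}\,\partial_{\mf a}f\,d\nu\;.
\end{equation*}
The square of this expression is at most $C\int|w|^2g\,d\nu$ times
$\sum_{\mf a}\lambda_{\mf a}^2\int m_{\mf a}(\partial_{\mf a}f)^2d\nu$.
The last sum is bounded by $C\mc E_g(f)$, by the Schwarz inequality
along the paths and Lemma \ref{paths} with
$\Phi=(\partial_bf)^2\min\{g,g\circ\sigma^b\}$. For the final assertion,
take $f=1$.
\end{proof}

We now construct fields from flows in the plane spanned by $e_1$ and
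$e_d$. Consider the following subsets of $\bb T_N^{d-1}\times\bb Z$,
where $2\le\ell\le N/4$:
\begin{equation*}
\begin{split}
Q_\ell&=\{ie_1+i'e_d:|i|\le\ell,\;|i'|\le\ell\}\setminus\{0\}\;,\\
Q_*&=\{ie_1+i'e_d:0\le i\le N/2,\;0\le i'\le N\}\;.
\end{split}
\end{equation*}

\begin{lemma}
\label{flow}
Fix a nonempty finite set $B\subset\bb Z^n$. Let $Q$ be one of the sets
above, and assume that it is disjoint from $B$. Let $y\in Q$, let $q$ be
a probability measure on $Q$, and let $G:\Lambda_N\to[-1,1]$. There is a
field $w$, depending linearly on $G$, such that
\begin{equation}
\label{divw}
\sum_{x\in\Lambda_N}G(x)\,\omega_{x+B}\Big\{\omega_{x+y}
-\sum_zq(z)\,\omega_{x+z}\Big\}=\dv w
\end{equation}
and
\begin{equation}
\label{expw}
\log\int\exp\Big\{\frac{c\,|w|^2}{|Q|\log N}\Big\}\,d\nu
\le\frac{CN^d}{|Q|}\;\cdot
\end{equation}
\end{lemma}

\begin{proof}
The effective resistance between opposite corners of an $m\times m$ grid
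is at most $C\log m$ \cite[Section 9.5]{lp}. In a rectangle of bounded
aspect ratio, any two sites are joined by a bounded number of diagonal
segments and at most one bond. Hence any two sites of $Q_*$, or of
$Q_\ell\cup\{0\}$, are joined inside that set by a unit flow of energy at
most $C\log N$. A flow between two sites of $Q_\ell$ can be made to avoid
the origin by adding circulations around the four adjacent plaquettes,
which multiplies its energy by at most a constant. Averaging over the
endpoint, we obtain a flow $\theta$ from $y$ to $q$, carried by the bonds
of $Q$, with $\sum_b\theta(b)^2\le C\log N$.

The left hand side of \eqref{divw} is then equal to
\begin{equation*}
\sum_{b=(p,p')\in\mc B}w_b\,(\omega_p-\omega_{p'})\;,\qquad
w_b=\sum_{x\in\Lambda_N}G(x)\,\theta(b-x)\,\omega_{x+B}\;.
\end{equation*}
Since $Q\cap B=\varnothing$, the function $w_b$ depends neither on
$\eta_p$ nor on $\eta_{p'}$. The difference $\omega_p-\omega_{p'}$ equals
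$J_b+\delta\,\omega_p\omega_{p'}$ if $p'=p+e_d$, and $J_b$ otherwise.
Thus \eqref{divw} holds if we set, for $p\in\Lambda_N$,
\begin{equation*}
w_p=(\beta-\alpha)\,\omega_{p+e_d}\,w_{(p,p+e_d)}\;.
\end{equation*}
This function does not depend on $\eta_p$, so that $w$ is a field, and
$|w|^2\le C\sum_bw_b^2$.

As $B\ne\varnothing$, $w_b$ has mean zero under $\nu$. Flipping $\eta_z$
changes it by at most $C\sum_{z'\in B}|\theta(b-z+z')|$, and the squares
of these numbers add up to at most $C\log N$. By the bounded differences
inequality, $\int\exp\{cw_b^2/\log N\}\,d\nu\le2$.

The function $w_b$ depends only on the sites in $p-Q+B$. This set meets
the corresponding set of at most $C|Q|$ other bonds. We can therefore
split $\mc B$ into $K=\lceil C|Q|\rceil+1$ classes, in each of which the
$w_b$ are independent. H\"older's inequality gives
\begin{equation*}
\int\exp\Big\{\frac c{K\log N}\sum_bw_b^2\Big\}\,d\nu\le2^{|\mc B|/K}\;,
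\end{equation*}
which proves \eqref{expw}.
\end{proof}

\section{Estimates on the stationary state}
\label{s8}

Let $L^*$ be the adjoint of $L$ in $L^2(\nu)$. By (H1), the transitions
which preserve the height leave $\nu$ invariant. By \eqref{Jb}, a bond
$b=(x,x+e_d)$ inside $\Lambda_N$ contributes
$\nu(\sigma^b\eta)/\nu(\eta)-1=\delta J_b$ to $L^*1$. The reservoirs
contribute $-\delta\omega_x$ at height $1$ and $\delta\omega_x$ at height
$N-1$. The linear terms cancel in each column, and
\begin{equation}
\label{Lstar}
L^*1=-\delta^2\sum_{x\in\Lambda_N}\omega_x\,\omega_{x+e_d}\;.
\end{equation}
The sign in this formula is what allows $\beta-\alpha$ to be large. A
macroscopic counterpart appears in \cite[Section 4.4]{bdgjl}.

\begin{lemma}
\label{prod}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, for
all positive densities $g$,
\begin{equation*}
\int g\,L^*1\,d\nu\le\epsilon D(g)+C_\epsilon N^{d-4}\log N\;.
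\end{equation*}
\end{lemma}

\begin{proof}
Let $q_0$ be the law of the difference of two independent uniform points
of the square $U=\{ie_1+i'e_d:0\le i,i'<\ell\}$. Then $q_0(0)=\ell^{-2}$,
and
\begin{equation*}
\sum_{x,z}q_0(z)\,\omega_x\omega_{x+z}
=\sum_{x\in\bb T_N^{d-1}\times\bb Z}
\Big(\ell^{-2}\sum_{z\in U}\omega_{x+z}\Big)^2\ge0\;.
\end{equation*}
Let $q$ be $q_0$ conditioned on $z\ne0$. It follows that
$\sum_{x,z}q(z)\omega_x\omega_{x+z}\ge-CN^d\ell^{-2}$. Apply Lemma
\ref{flow} with $B=\{0\}$, $Q=Q_\ell$, $y=e_d$ and $G=1$. By
\eqref{Lstar},
\begin{equation*}
L^*1\le-\delta^2\dv w+CN^{d-2}\ell^{-2}\;.
\end{equation*}
By the entropy inequality, \eqref{expw} and Lemma \ref{paths},
\begin{equation*}
\int|w|^2g\,d\nu\le C\log N\,\{\ell^2N^2D(g)+N^d\}\;.
\end{equation*}
The last assertion of Lemma \ref{ibp} now gives
\begin{equation*}
\int g\,L^*1\,d\nu\le C\,\frac{\ell\sqrt{\log N}}N\,D(g)
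+C\sqrt{D(g)\,N^{d-4}\log N}+CN^{d-2}\ell^{-2}\;.
\end{equation*}
Choose $\ell=\lfloor\epsilon'N/\sqrt{\log N}\rfloor$ with $\epsilon'$
small, and apply Young's inequality to the middle term.
\end{proof}

The next result contains Lemma \ref{entropy}.

\begin{lemma}
\label{fisher}
The density $h=d\mu/d\nu$ satisfies
\begin{equation*}
D(h)\le CN^{d-4}\log N\;,\qquad
\Ent(h)+\log\int h^2d\nu\le CN^{d-2}\log N\;.
\end{equation*}
\end{lemma}

\begin{proof}
By irreducibility, $h>0$. For $1<p\le2$, let $g_p=h^p/\int h^pd\nu$ and
$\vartheta=2(p-1)/p\in(0,1]$. The inequality
$t^\vartheta-1\le\vartheta(t-1)$, with $t=(y/x)^{p/2}$, reads
\begin{equation*}
x\,(y^{p-1}-x^{p-1})\le\vartheta\,x^{p/2}(y^{p/2}-x^{p/2})\;,
\quad x,y>0\;.
\end{equation*}
By stationarity, $\int h\,L(h^{p-1})\,d\nu=0$. Therefore
\begin{equation*}
\begin{split}
0&\le2\int\sqrt{g_p}\,L\sqrt{g_p}\,d\nu\\
&=\int g_p\,L^*1\,d\nu-\sum_{\eta,\xi}\nu(\eta)R(\eta,\xi)
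\Big\{\sqrt{g_p(\xi)}-\sqrt{g_p(\eta)}\Big\}^2\;.
\end{split}
\end{equation*}
The ratios $\nu(\sigma^b\eta)/\nu(\eta)$ are bounded, so by \eqref{ell}
the last sum is at least $cD(g_p)$. By Lemmas \ref{prod} and
\ref{paths},
\begin{equation*}
D(g_p)\le CN^{d-4}\log N\;,\qquad\Ent(g_p)\le CN^{d-2}\log N\;,
\end{equation*}
uniformly in $p$. Letting $p\downarrow1$ bounds $D(h)$ and $\Ent(h)$. To
bound $\int h^2d\nu$, integrate over $[1,2]$ the identity
$(d/dp)\{p^{-1}\log\int h^pd\nu\}=p^{-2}\Ent(g_p)$.
\end{proof}

We also need the Kipnis-Varadhan inequality for a stationary,
nonreversible chain \cite{clo,klo}. For a real function $V$ with
$E_\mu[V]=0$, let $\|V\|_{-1}$ be the smallest constant such that
$E_\mu[Vf]^2\le\|V\|_{-1}^2\,E_\mu[f(-Lf)]$ for all $f$. If $V_s$ has
mean zero and is of class $C^1$ in $s$, then
\begin{equation}
\label{kv}
\Big\|\int_0^TV_s(\eta(s))\,ds\Big\|_2^2\le2\int_0^T\|V_s\|_{-1}^2\,ds\;.
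\end{equation}
We recall the argument. Let $L^\dagger$ be the adjoint of $L$ in
$L^2(\mu)$, and solve $-(L+L^\dagger)f_s=2V_s$. The Dynkin martingales of
$f_s(\eta(s))$ for the process and for its time reversal add up to
$2\int_0^TV_s(\eta(s))\,ds$, and each has variance
$2\int_0^T\|V_s\|_{-1}^2ds$.

\begin{proof}[Proof of Lemma \ref{bg}]
We may take $G_s$ real. We may also replace $\bar\eta_{x+A}$ by
$\omega_{x+A}$, since the factor $\chi_x^{|A|}$ can be absorbed in
$G_s$. After a translation, assume that $0\in A$ and that all points of
$A$ have a nonpositive first coordinate. Then $B=A\setminus\{0\}$ is
nonempty and disjoint from $Q_*$. Apply Lemma \ref{flow} with $Q=Q_*$,
$y=0$, and $q$ the point mass at $Ne_d$. As $\omega_{x+Ne_d}=0$,
\begin{equation*}
\sum_xG_s(x)\,\omega_{x+A}=\dv w_s\;.
\end{equation*}

Since $|Q_*|$ is of order $N^2$, the Schwarz inequality, \eqref{expw}
and Lemma \ref{fisher} give
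\begin{equation*}
\log E_\mu\Big[\exp\Big\{\frac{c\,|w_s|^2}{N^2\log N}\Big\}\Big]
\le CN^{d-2}\log N\;.
\end{equation*}
Hence $\mu\{|w_s|^2>KN^d(\log N)^2\}\le N^{-20}$ for a large constant
$K$. The construction of $w_s$ also gives the deterministic bound
$|w_s|^2\le CN^{d+2}\log N$.

Write $\dv w_s=V_s'+V_s''$ as in Lemma \ref{ibp}, with $g=h$. By the
two bounds just obtained and Lemma \ref{fisher},
\begin{equation*}
E_\mu[|w_s|^2]\le CN^d(\log N)^2\;,\qquad
E_\mu[(V_s'')^2]\le CE_\mu[S^2|w_s|^2]\le CN^{2d-4}(\log N)^3\;.
\end{equation*}
By \eqref{ell}, $\mc E_h(f)\le CE_\mu[f(-Lf)]$. Lemma \ref{ibp} thus
shows that $V_s'$ has mean zero and that
$\|V_s'\|_{-1}\le CN^{d/2}\log N$. Apply \eqref{kv} to $V_s'$ and
Minkowski's inequality to $V_s''$, and divide by $N^{d/2}$.
\end{proof}

\section{The operators $\mc A_k$}
\label{s9}

We use the following theorem of Wei \cite[Theorem 1.3]{wei}, stated here
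in finite dimension. If $\mc H$ is an operator on a complex Hilbert
space with $\operatorname{Re}\langle\mc H\psi,\psi\rangle\ge0$ for all
$\psi$, then
\begin{equation}
\label{gp}
\|e^{-t\mc H}\|\le e^{\pi/2-t\Psi}\;,\qquad
\Psi=\inf\{\|(\mc H-\ii\lambda)\psi\|:\lambda\in\bb R,\;\|\psi\|=1\}\;.
\end{equation}
The lower bound on $\Psi$ below is a discrete version of a multiplier
argument which is standard for shear flows; see for instance \cite{cg}.

\begin{lemma}
\label{decay}
For all $k\ne0$, all $G$ of mode $k$ and all $t\ge0$,
\begin{equation*}
\|P_tG\|_N\le e^{\pi/2}\exp\{-c\,|k|^{-\kappa}N^{-4/3}\,t\}\,\|G\|_N\;.
\end{equation*}
\end{lemma}

\begin{proof}
The periodic part of $\Delta^\perp$, if there is one, commutes with the
rest of $\mc A_k$ and generates contractions. It is thus enough to
consider $\mc H=-\Delta-\ii\varphi_k$ on $\ell^2(\{1,\dots,N-1\})$, with
zero boundary values. By (H3), $k\cdot j''$ has a constant sign on
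$[\alpha,\beta]$. Conjugating if necessary, we may assume that
$\varphi_k(x+1)-\varphi_k(x)\ge m^{-3}$, where
$m=(C|k|^\kappa N^2)^{1/3}\ge1$.

Fix $\lambda\in\bb R$ and $\psi$ with $\|\psi\|=1$. Let
$f=(\mc H-\ii\lambda)\psi$ and $\epsilon=\|f\|$. The real part of
$\langle f,\psi\rangle$ gives $\|\nabla\psi\|^2\le\epsilon$, so that
\begin{equation*}
\|\psi\|_\infty^2\le2\|\psi\|\,\|\nabla\psi\|\le2\sqrt\epsilon\;.
\end{equation*}
There is $x_0\in\bb R$ such that $\varphi_k(x)+\lambda$ has the sign of
$x-x_0$ and modulus at least $m^{-3}|x-x_0|$. Let $\zeta(x)$ be
$(x-x_0)/m$, truncated to $[-1,1]$. The imaginary part of
$\langle f,\zeta\psi\rangle$ gives
\begin{equation*}
m^{-2}\sum_{|x-x_0|\ge m}|\psi(x)|^2
\le\sum_x(\varphi_k(x)+\lambda)\,\zeta(x)\,|\psi(x)|^2
\le\epsilon+m^{-1}\sqrt\epsilon\;.
\end{equation*}
At most $3m$ sites satisfy $|x-x_0|<m$. Hence
$1\le m^2\epsilon+7m\sqrt\epsilon$, which forces $m\sqrt\epsilon\ge1/8$.
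Thus $\Psi\ge(8m)^{-2}\ge c|k|^{-\kappa}N^{-4/3}$, and \eqref{gp}
applies.
\end{proof}

\begin{lemma}
\label{kelvin}
Fix $k\in\bb Z^n$, real numbers $s\le t$, and a continuous function
$f:\Gamma\to\bb C$. For $s\le r\le t$, define on $\Gamma_N$
\begin{equation*}
\Theta_r=\big(f\,e^{-\gamma_k(t^3-r^3)}\big)(\cdot/N)\,
\exp\{-\ii rN^{4/3}\varphi_k\}\;.
\end{equation*}
Then $\|P_{(t-s)N^{4/3}}(\mf e_k\Theta_t)-\mf e_k\Theta_s\|_N\to0$.
\end{lemma}

\begin{proof}
By \eqref{contr} and approximation in $L^2(\Gamma)$, we may assume that
$f$ is smooth and vanishes near the boundary. As a function of
$u=x''/N$, $\Theta_r$ is a smooth amplitude multiplied by
$\exp\{-2\pi\ii rN^{1/3}k\cdot v(u_d)\}$. Its derivatives of order $m$
are $O(N^{m/3})$. A Taylor expansion gives, uniformly in $x''$ and $r$,
\begin{equation*}
N^{4/3}\Delta^\perp\Theta_r=-3r^2\gamma_k\Theta_r+O(N^{-1/3})\;.
\end{equation*}
On the other hand,
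$\partial_r\Theta_r=(3r^2\gamma_k-\ii N^{4/3}\varphi_k)\Theta_r$. Hence
$(\partial_r+N^{4/3}\mc A_k)\Theta_r=O(N^{-1/3})$. By \eqref{contr}, the
derivative of $r\mapsto P_{(r-s)N^{4/3}}(\mf e_k\Theta_r)$ is
$O(N^{-1/3})$ in the uniform norm. It remains to integrate over $[s,t]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bc} J. Bedrossian, M. Coti Zelati: Enhanced dissipation,
hypoellipticity, and anomalous small noise inviscid limits in shear
flows. Arch. Ration. Mech. Anal. {\bf 224}, 1161--1204 (2017).

\bibitem{bemm} O. Benois, R. Esposito, R. Marra, M. Mourragui:
Hydrodynamics of a driven lattice gas with open boundaries: the
asymmetric simple exclusion. arXiv:math-ph/0202014.

\bibitem{bdgjl} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio,
C. Landim: Macroscopic fluctuation theory for stationary non-equilibrium
states. J. Stat. Phys. {\bf 107}, 635--675 (2002).

\bibitem{bw} W. Bryc, Y. Wang: Limit fluctuations for density of
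asymmetric simple exclusion processes with open boundaries. Ann. Inst.
H. Poincar\'e Probab. Statist. {\bf 55}, 2169--2194 (2019).

\bibitem{clo} C.-C. Chang, C. Landim, S. Olla: Equilibrium fluctuations
of asymmetric simple exclusion processes in dimension $d\ge3$. Probab.
Theory Related Fields {\bf 119}, 381--409 (2001).

\bibitem{cg} M. Coti Zelati, T. Gallay: Enhanced dissipation and Taylor
dispersion in higher-dimensional parallel shear flows. J. London Math.
Soc. {\bf 108}, 1358--1392 (2023).

\bibitem{delo} B. Derrida, C. Enaud, C. Landim, S. Olla: Fluctuations in
the weakly asymmetric exclusion process with open boundary conditions.
J. Stat. Phys. {\bf 118}, 795--811 (2005).

\bibitem{del} B. Derrida, C. Enaud, J. L. Lebowitz: The asymmetric
exclusion process and Brownian excursions. J. Stat. Phys. {\bf 115},
365--382 (2004).

\bibitem{gjmm} P. Gon\c calves, M. Jara, R. Marinho, O. Menezes: CLT for
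NESS of a reaction-diffusion model. Probab. Theory Related Fields
{\bf 190}, 337--377 (2024).

\bibitem{glm} P. Gon\c calves, C. Landim, A. Milan\'es: Nonequilibrium
fluctuations of one-dimensional boundary driven weakly asymmetric
exclusion processes. Ann. Appl. Probab. {\bf 27}, 140--177 (2017).

\bibitem{js} J. Jacod, A. N. Shiryaev: {\it Limit Theorems for
Stochastic Processes}, second edition. Springer, 2003.

\bibitem{jm} M. Jara, O. Menezes: Non-equilibrium fluctuations of
interacting particle systems. arXiv:1810.09526.

\bibitem{kls} S. Katz, J. L. Lebowitz, H. Spohn: Nonequilibrium steady
states of stochastic lattice gas models of fast ionic conductors.
J. Stat. Phys. {\bf 34}, 497--537 (1984).

\bibitem{klo} T. Komorowski, C. Landim, S. Olla: {\it Fluctuations in
Markov Processes}. Springer, 2012.

\bibitem{lmo} C. Landim, A. Milan\'es, S. Olla: Stationary and
nonequilibrium fluctuations in boundary driven exclusion processes.
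Markov Process. Related Fields {\bf 14}, 165--184 (2008).

\bibitem{ls} C. Landim, S. Sethuraman: Non-equilibrium fluctuations of
gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.

\bibitem{lp} D. A. Levin, Y. Peres: {\it Markov Chains and Mixing
Times}, second edition. American Mathematical Society, 2017.

\bibitem{ld} J. F. Lutsko, J. W. Dufty: Long-ranged correlations in
sheared fluids. Phys. Rev. E {\bf 66}, 041206 (2002).

\bibitem{m} Q. Moulard: Superdiffusive invariance principle for the
two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.

\bibitem{s} H. Spohn: Long range correlations for stochastic lattice
gases in a non-equilibrium steady state. J. Phys. A {\bf 16}, 4275--4291
(1983).

\bibitem{wada} H. Wada: Shear-induced quench of long-range correlations
in a liquid mixture. Phys. Rev. E {\bf 69}, 031202 (2004).

\bibitem{wei} D. Wei: Diffusion and mixing in fluid flow via the
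resolvent estimate. Sci. China Math. {\bf 64}, 507--518 (2021).

\bibitem{y} H.-T. Yau: $(\log t)^{2/3}$ law of the two dimensional
asymmetric simple exclusion process. Ann. of Math. {\bf 159}, 377--405
(2004).

\end{thebibliography}
\end{document}
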